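\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\Po}{\mathcal P}
\DeclareMathOperator{\supp}{supp}

\title[Entanglement principle and the phase problem]{Entanglement principle and the phase problem for scattering in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the phase problem of scattering theory in $\R^n$ with $n$ even, that is, the recovery of a scatterer from the modulus of its scattering amplitude. We first prove an entanglement principle: a linear relation between amplitudes whose coefficients are single-valued in the wave number holds separately for all iterated amplitudes. We then apply it to the differential cross section, known for an interval of energies and arbitrarily small apertures. These data determine every sound-soft obstacle up to translation. They also determine a bounded, real, compactly supported potential up to translation, among all such potentials, unless it belongs to an explicit exceptional class. This class contains no potential of one sign, no potential with a bound state, and at most one positive multiple of any given potential. No reference scatterer, near-field information, smallness or symmetry is needed.
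\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A detector in a scattering experiment counts particles or records an intensity. It measures the differential cross section, which is the squared modulus of the scattering amplitude, and it loses the phase.

The classical uniqueness theorems of inverse scattering all use this phase. A potential is recovered from the high-energy limit of its complex amplitude, and Schiffer's theorem recovers an obstacle from the complex amplitude at one energy. The question of what the modulus alone determines is known as the \emph{phase problem}. For quantum scattering it is the subject of \cite[Chapter X]{CS89}, and for obstacles it was taken up by Kress and Rundell \cite{KR97}.

We approach it with an idea from nonlocal equations. The \emph{entanglement principle} of Feizmohammadi, Krupchyk and Uhlmann \cite{FKU24} says that nonresonant fractional powers of the Laplacian, applied to functions which vanish on an open set, cannot cancel each other on that set. It has been developed in \cite{FL24,Lin26,LL26}. Lai, Lin and Yan \cite{LLY25} extended it to fractional powers of the heat operator, where vanishing in the past takes the place of compactness or of fast spatial decay. In these works a single relation among several nonlocal terms splits into one relation for each term.

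Our equations are local, but in even dimensions their outgoing solutions contain all powers of $\log k$, where $k$ is the wave number. These are the derivatives of the fractional powers $k^s$ at $s=0$. We show that they can be disentangled in the same way, and that this restores the phase.

\subsection{Mathematical formulations and main results}

Throughout, $n\ge2$ is even and $\Sp$ is the unit sphere of $\R^n$. A \emph{potential} is a real function $q\in L^\infty(\R^n)$ with compact support. An \emph{obstacle} is a nonempty bounded open set $D\subset\R^n$ with $C^2$ boundary such that $\R^n\setminus\overline D$ is connected. A \emph{scatterer} is either of the two. For $k>0$ and $\omega\in\Sp$, let $u$ be the solution of
\[
(-\Delta+q-k^2)u=0\ \text{ in }\R^n,
\qquad\text{or of}\qquad
\begin{cases}(-\Delta-k^2)u=0&\text{in }\R^n\setminus\overline D,\\ u=0&\text{on }\partial D,\end{cases}
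\]
for which $u-e^{ik\omega\cdot x}$ is outgoing. The \emph{scattering amplitude} $a$ is defined by
\[
u(r\theta)=e^{ikr\omega\cdot\theta}-c_nk^{\frac{n-3}2}r^{-\frac{n-1}2}e^{ikr}\big(a(k,\theta,\omega)+o(1)\big),\qquad r\to\infty,\quad\theta\in\Sp .
\]
The constant $c_n$ is chosen so that $a=\int e^{-ik\theta\cdot x}qu\,dx$ for potentials. Up to a known factor, $|a|^2$ is the differential cross section. Translating a scatterer by $x_0$ multiplies $a$ by $e^{-ik(\theta-\omega)\cdot x_0}$, so uniqueness can hold at best up to translation.

\subsubsection{Previous work on the phase problem}

At a fixed energy and under spherical symmetry, Newton \cite{New68} and Martin \cite{Mar69} obtained the phase from unitarity, up to $a\mapsto-\overline a$, under a smallness condition. Crichton \cite{Cri66} found further ambiguities when that condition fails.

At high energies the cross section gives $|\widehat q|$. This leads to Fourier phase retrieval \cite{Ros84,GKR20}, which cannot distinguish $q(x)$ from $q(-x)$ and has further solutions when $\widehat q$ factorizes. For instance, $f*g$ and $f*g(-\,\cdot)$ have the same Fourier modulus for all real $f,g\in C_c^\infty(\R^n)$. For obstacles, the modulus is known to determine the shape within the class of smooth strictly convex bodies \cite{Maj76} and within the class of balls \cite{LZ10}.

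The available theorems for general scatterers change the experiment. Klibanov \cite{Kli14} and Novikov \cite{Nov15}, among others, use the modulus of the wave field at finite distance. Novikov \cite{Nov16} and Novikov--Sivkin \cite{NS21} measure cross sections in the presence of known background scatterers. Superpositions of two incident waves are used in \cite{XZZ18}, and a reference ball in \cite{ZG18}. To our knowledge, it has been open in every dimension $n\ge2$ whether the cross section of the scatterer alone determines a general potential or obstacle up to translation.

\subsubsection{Main results}

Write $k=e^z$ and $\alpha(z;\theta,\omega):=a(e^z,\theta,\omega)$. This function continues meromorphically to $z\in\C$; see Section \ref{sec:prel}. Let $\A(z)$ be the operator on $L^2(\Sp)$ with kernel $\alpha(z;\cdot,\cdot)$, and let $\alpha^{(m)}(z;\cdot,\cdot)$ be the kernel of $\A(z)^m$. We call a meromorphic function of $z$ \emph{single-valued} if it has period $2\pi i$, so that it is a function of $k$.

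\begin{enumerate}[label=\textbf{(IP-1)},leftmargin=*]
\item \emph{Suppose that a combination of amplitudes with single-valued coefficients is single-valued. Does the same combination of the iterated amplitudes $\alpha^{(m)}$ vanish?}
\end{enumerate}

\begin{remark}
The parity of $n$ matters here. In odd dimensions every amplitude is itself single-valued, so the hypothesis is empty and the answer is negative. This corresponds to the failure of the principle in \cite{LLY25} for exponents which differ by an integer.
\end{remark}

\begin{theorem}[Entanglement principle]\label{thm:ent}
Let $n$ be even. Let $\alpha_1,\dots,\alpha_N$ be the amplitudes of $N$ scatterers, let $\theta_j,\omega_j\in\Sp$, and let $b_0,\dots,b_N$ be single-valued meromorphic functions. If
\begin{equation}\label{eq:rel}
\sum_{j=1}^Nb_j(z)\,\alpha_j(z;\theta_j,\omega_j)=b_0(z)
\end{equation}
for $z$ in a real interval, then
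\begin{equation}\label{eq:relm}
\sum_{j=1}^Nb_j(z)\,\alpha_j^{(m)}(z;\theta_j,\omega_j)=0\qquad\text{for every }m\ge2,
\end{equation}
as an identity between meromorphic functions on $\C$.
\end{theorem}

We use this principle to compare two scatterers whose amplitudes satisfy
\begin{equation}\label{eq:data}
|a_1|=|a_2|\quad\text{on some nonempty open subset of }(0,\infty)\times\Sp\times\Sp .
\end{equation}

\begin{enumerate}[label=\textbf{(IP-2)},leftmargin=*]
\item \emph{Does \eqref{eq:data} force the two scatterers to be translates of each other?}
\end{enumerate}

For obstacles the answer is affirmative without any restriction.

\begin{theorem}[Global uniqueness for obstacles]\label{thm:obs}
Let $n$ be even. If the amplitudes of two obstacles $D_1,D_2$ satisfy \eqref{eq:data}, then $D_2=D_1+x_0$ for some $x_0\in\R^n$.
\end{theorem}

For potentials our argument needs one simple eigenvalue.

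\begin{assumption}\label{ass}
For at least one $z\in\C$ which is not a pole, $\A(z)$ has a nonzero eigenvalue of algebraic multiplicity one.
\end{assumption}

It suffices, for example, that the scattering matrix has a simple eigenvalue other than $1$ at a single energy. We will show that Assumption \ref{ass} holds for every nonzero potential outside the following class.

\begin{definition}\label{def:exc}
A potential $q\not\equiv0$ is \emph{exceptional} if $\Delta\phi=q\phi$ has a solution $\phi>0$ on $\R^n$ with $\phi(x)=1+O(|x|^{-n})$ as $|x|\to\infty$.
\end{definition}

\begin{theorem}[Global uniqueness for potentials]\label{thm:pot}
Let $n$ be even and let $q_1,q_2$ be potentials. Suppose that $q_1$ is not exceptional, or that it satisfies \textbf{Assumption \ref{ass}}. Then \eqref{eq:data} implies that $q_2=q_1(\cdot-x_0)$ for some $x_0\in\R^n$.
\end{theorem}

Nothing is assumed about $q_2$. An exceptional potential has no bound state, and both its scattering length and its zero-energy dipole moment vanish. It must change sign, and each ray $\{tq:t>0\}$ contains at most one exceptional potential; see Remark \ref{rem:exc}.

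Theorem \ref{thm:pot} has no counterpart in the Born approximation. In particular, the cross section distinguishes a non-exceptional $q(x)$ from $q(-x)$ unless $q$ is symmetric about a point.

\begin{remark}
Two cases of (IP-2) remain open. We obtain nothing in odd dimensions. In even dimensions we cannot compare two exceptional potentials which both violate Assumption \ref{ass}, although we know of no nonzero potential that violates it. We also use an interval of energies in an essential way, and we make no claim about stability.
\end{remark}

\subsection{Organization of the article}
Section \ref{sec:prel} continues the amplitude to all $z\in\C$ and relates its values on different sheets. Theorem \ref{thm:ent} is proved in Section \ref{sec:ent}. In Section \ref{sec:IP} we recover the phase up to a gauge factor, verify Assumption \ref{ass}, and prove Theorems \ref{thm:pot} and \ref{thm:obs}.

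\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
For a potential $q$ we fix a ball $\Omega\supset\supp q$ centered at the origin. The bracket $\langle\cdot,\cdot\rangle$ is the \emph{bilinear} pairing on $\Omega$ or on $\partial D$, and an operator is called symmetric if it equals its transpose. We write $\widehat q(\xi)=\int e^{-ix\cdot\xi}q\,dx$.

Operators on $L^2(\Sp)$ are identified with their kernels. Let $K$ have a smooth kernel. The formula
\begin{equation}\label{eq:kernel}
K(1-wK)^{-1}=K+wK(1-wK)^{-1}K
\end{equation}
shows that $K(1-wK)^{-1}$ is meromorphic in $w\in\C$ with values in the continuous kernels. For $\kappa\ne0$, its residue at $w=1/\kappa$ is $-\Pi_\kappa(K)$. Here $\Pi_\kappa(K)$ is the Riesz projection, which is zero if $\kappa$ is not an eigenvalue. The rank of $\Pi_\kappa(K)$ is the integral of its kernel over the diagonal, and $\kappa$ is \emph{simple} if this rank is one. A simple nonzero eigenvalue persists under perturbations which are small in norm.

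\subsection{The fundamental solution in even dimensions}
Let $\nu=n/2-1$, which is an integer. The outgoing fundamental solution of $-\Delta-k^2$ is $\frac i4\big(\frac{k}{2\pi|x|}\big)^\nu H^{(1)}_\nu(k|x|)$. By the series for the Bessel function $Y_\nu$ \cite[(10.8.1)]{DLMF}, it is the value at $\lambda=k^2$, $L=\log k-i\pi/2$ of
\[
\Phi_{\lambda,L}:=\Phi^0_\lambda+L\,\Phi^1_\lambda .
\]
Here
\begin{equation}\label{eq:Phi1}
\Phi^1_{k^2}(x)=-\beta(k)\int_\Sp e^{ik\eta\cdot x}\,d\eta,\qquad \beta(k):=(2\pi)^{-n}k^{n-2},
\end{equation}
and $\Phi^0_\lambda(x)=|x|^{2-n}h(\lambda|x|^2)+\Phi^1_\lambda(x)\log|x|$, where $h$ is entire with real Taylor coefficients. We treat $\lambda$ and $L$ as independent complex variables. Convolution with $\Phi_{\lambda,L}$, denoted by the same symbol, is an entire family of operators $H^s_{\rm comp}\to H^{s+2}_{\rm loc}$.

Two special cases will be needed. The function $\Phi_{0,L}$ is the Newtonian kernel if $n\ge4$, and it equals $-\frac1{2\pi}(\log|x|+L)+\text{const}$ if $n=2$. For $p>0$ we have $\Phi_{-p^2,\log p}=(p^2-\Delta)^{-1}$, and
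\begin{equation}\label{eq:yukawa}
\Phi_{-p^2,\log p}(r\theta-y)=c\,r^{-\frac{n-1}2}e^{-pr}\big(e^{p\theta\cdot y}+o(1)\big),\qquad r\to\infty,
\end{equation}
with $c=c(p)>0$, locally uniformly in $y$.

\subsection{The scattering amplitude and its continuation}
For a potential and for an obstacle, respectively, set
\[
W(\lambda,L):=q(1+\Phi_{\lambda,L}\,q)^{-1}\ \text{ on }L^2(\Omega),
\qquad
W(\lambda,L):=S_{\lambda,L}^{-1},
\]
where $S_{\lambda,L}\colon H^{-1/2}(\partial D)\to H^{1/2}(\partial D)$ is the single layer operator with kernel $\Phi_{\lambda,L}(x-y)$. The operators being inverted are entire in $(\lambda,L)$ and Fredholm of index zero. They are invertible at $(-p^2,\log p)$ for large $p>0$; for the single layer operator see \cite[Chapters 6--8]{McL00}.

We call $(\lambda,L)$ \emph{regular} if the inverse exists. In that case $W(\lambda,L)$ is symmetric. For regular $(k^2,L)$, let $F(k,L)$ be the operator on $L^2(\Sp)$ with the real-analytic kernel
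\[
F(k,L;\theta,\omega):=\big\langle e^{-ik\theta\cdot x},\,W(k^2,L)\,e^{ik\omega\cdot x}\big\rangle .
\]
Since $W$ is symmetric and the scatterer is real,
\begin{equation}\label{eq:sym}
F(k,L;\theta,\omega)=F(-k,L;\omega,\theta),\qquad
\overline{F(k,L;\theta,\omega)}=F(-\overline k,\overline L;\theta,\omega).
\end{equation}

\begin{lemma}\label{lem:mob}
Let $(k^2,L)$ and $(k^2,L_0)$ be regular. Put $F=F(k,L)$, $F_0=F(k,L_0)$ and $w=(L-L_0)\beta(k)$. Then $1-wF_0$ is invertible, and
\begin{equation}\label{eq:mob}
F-F_0=wFF_0=wF_0F,\qquad F=F_0(1-wF_0)^{-1}.
\end{equation}
Consequently $\kappa\mapsto\kappa/(1-w\kappa)$ maps the nonzero eigenvalues of $F_0$ onto those of $F$ and preserves the Riesz projections.
\end{lemma}

\begin{proof}
For both kinds of scatterer, the resolvent identity reads
\[
W(\lambda,L)-W(\lambda,L_0)=-(L-L_0)\,W(\lambda,L)\,\Phi^1_\lambda\,W(\lambda,L_0).
\]
Inserting \eqref{eq:Phi1} gives $F-F_0=wFF_0$, and exchanging $L$ and $L_0$ gives $F-F_0=wF_0F$. Hence $1+wF$ is the inverse of $1-wF_0$, and the rest follows.
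\end{proof}

By the analytic Fredholm theorem, $(e^{2z},z-i\pi/2)$ is regular for all $z$ outside a discrete set $\Po\subset\C$, and
\begin{equation}\label{eq:alpha}
\A(z):=F(e^z,z-i\pi/2)
\end{equation}
is meromorphic on $\C$. For real $z\notin\Po$ and $k=e^z$, the scattered wave is minus the volume or single layer potential of the density $We^{ik\omega\cdot x}$. Thus \eqref{eq:alpha} is the continuation of the amplitude announced in Section \ref{sec:intro}. When several scatterers are present, $\Po$ denotes the union of their sets. Relations between the sheets, such as the following ones, are familiar from the theory of resonances; see \cite{CH16}.

\begin{lemma}\label{lem:sheets}
Away from $\Po$ the following identities hold, with $\beta=\beta(e^z)$:
\begin{align}
\A(z+2\pi i\ell)&=\A(z)\big(1-2\pi i\ell\beta\,\A(z)\big)^{-1},\qquad\ell\in\Z,\label{eq:sheet}\\
|\alpha(z;\theta,\omega)|^2&=\alpha(z;\theta,\omega)\,\alpha(z+i\pi;\theta,\omega),\qquad z\in\R,\label{eq:mod}\\
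\alpha(z+i\pi;\omega,\omega)-\alpha(z;\omega,\omega)&=i\pi\beta\int_\Sp\alpha(z;\omega,\eta)\,\alpha(z+i\pi;\omega,\eta)\,d\eta .\label{eq:opt}
\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{eq:sheet} is Lemma \ref{lem:mob} with $L-L_0=2\pi i\ell$, and \eqref{eq:mod} follows from the second identity in \eqref{eq:sym}. For \eqref{eq:opt}, which is the optical theorem, take $k=e^z$, $L_0=z-i\pi/2$ and $L=L_0+i\pi$. By \eqref{eq:sym} we have $F(k,L;\eta,\omega)=\alpha(z+i\pi;\omega,\eta)$. Now evaluate $F-F_0=wF_0F$ on the diagonal.
\end{proof}

\section{The entanglement principle}\label{sec:ent}

We need one growth estimate. If $K$ is of trace class with singular values $s_j$, then $\det(1-wK)$ and $\det(1-wK)(1-wK)^{-1}$ are entire in $w$, and both are bounded in norm by $\prod_j(1+|w|s_j)$; see \cite[Theorem V.5.1]{GK69}.

\begin{lemma}\label{lem:growth}
Let $K$ have a smooth kernel on $\Sp\times\Sp$, and let $\theta,\omega\in\Sp$. Then
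\[
\det(1-wK)\qquad\text{and}\qquad\det(1-wK)\,\big[K(1-wK)^{-1}\big](\theta,\omega)
\]
are entire functions of $w$, bounded by $Ce^{C|w|^{1/2}}$.
\end{lemma}

\begin{proof}
The singular values of $K$ decay faster than any power of $j$, so $\sum_js_j^{1/2}<\infty$. Since $\log(1+t)\le t^{1/2}$ for $t\ge0$, we get $\prod_j(1+|w|s_j)\le e^{C|w|^{1/2}}$. The bound for the kernel now follows from \eqref{eq:kernel}.
\end{proof}

\begin{remark}
The next proof follows the scheme of \cite{FKU24,LLY25}. There, one relation is turned into a sequence of relations by applying integer powers of the local operator. The sequence is interpolated by a holomorphic function of controlled growth, and the terms are then told apart by their poles. Here the integer counts turns around $k=0$. The poles come from the eigenvalues of $\A$, and not from Gamma functions.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
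By analytic continuation, \eqref{eq:rel} holds on $\C$. Fix $z$ such that no point of $z+2\pi i\Z$ lies in $\Po$ or is a pole of some $b_j$. This excludes only countably many $z$. Write $K_j=\A_j(z)$, and consider the meromorphic function
\[
G(w):=\sum_{j=1}^Nb_j(z)\big[K_j(1-wK_j)^{-1}\big](\theta_j,\omega_j)-b_0(z).
\]
Let $w_\ell=2\pi i\ell\beta(e^z)$, and note that $\beta(e^z)\neq0$. The $b_j$ are single-valued, so \eqref{eq:sheet} and \eqref{eq:rel} at the point $z+2\pi i\ell$ give
\[
G(w_\ell)=0\qquad\text{for all }\ell\in\Z .
\]
By Lemma \ref{lem:growth}, the function $G(w)\prod_j\det(1-wK_j)$ is entire and bounded by $Ce^{C|w|^{1/2}}$. If it were not identically zero, Jensen's formula would allow it only $O(r^{1/2})$ zeros in $|w|\le r$. But it vanishes on an arithmetic progression. Hence $G\equiv0$.

The coefficient of $w^{m-1}$ in the Taylor series of $G$ at the origin is the left-hand side of \eqref{eq:relm}. This proves \eqref{eq:relm} outside a countable set, and so on all of $\C$.
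\end{proof}

We will use the principle through the following consequence of \eqref{eq:relm}.

\begin{lemma}\label{lem:proj}
Let $K_1,\dots,K_N$ have smooth kernels, and let $b_j\in\C$. If $\sum_jb_jK_j^m(\theta_j,\omega_j)=0$ for all $m\ge2$, then
\[
\sum_jb_j\,\Pi_\kappa(K_j)(\theta_j,\omega_j)=0\qquad\text{for every }\kappa\ne0 .
\]
\end{lemma}

\begin{proof}
The meromorphic function $\sum_jb_j[K_j(1-wK_j)^{-1}](\theta_j,\omega_j)$ is constant near $w=0$, hence everywhere. Take its residue at $w=1/\kappa$.
\end{proof}

\section{Inverse problems and proof of main results}\label{sec:IP}

\subsection{Recovery of the phase up to a gauge}
The data \eqref{eq:data} are quadratic in the amplitudes, so Theorem \ref{thm:ent} does not apply to them directly. As is usual in phase retrieval \cite{Ros84,GKR20}, we continue the quotient of the two amplitudes analytically. The point is that this quotient turns out to be single-valued.

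\begin{proposition}\label{prop:gauge}
Let two scatterers satisfy \eqref{eq:data}. Then $|\alpha_1(z)|=|\alpha_2(z)|$ on $\Sp\times\Sp$ for all real $z\notin\Po$.

Moreover, let $z\in\C\setminus\Po$, and let $\kappa\ne0$ be a simple eigenvalue of $\A_1(z)$. Then $\kappa$ is a simple eigenvalue of $\A_2(z)$, and the corresponding eigenfunctions $e_1,e_2$ satisfy
\begin{equation}\label{eq:gauge}
e_1(\theta)\,e_2(\omega)\,\alpha_2(z;\theta,\omega)=e_2(\theta)\,e_1(\omega)\,\alpha_1(z;\theta,\omega),\qquad\theta,\omega\in\Sp .
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{eq:mod}, and continue analytically first in $(\theta,\omega)$ and then in $z$. This gives
\begin{equation}\label{eq:prod}
\alpha_1(z;\theta,\omega)\,\alpha_1(z+i\pi;\theta,\omega)=\alpha_2(z;\theta,\omega)\,\alpha_2(z+i\pi;\theta,\omega)
\end{equation}
for all $z\in\C$ and $\theta,\omega\in\Sp$. The first assertion follows.

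\smallskip
\emph{Step 1: arbitrary directions.} Fix $\theta,\omega$. We claim that
\begin{equation}\label{eq:cross}
\alpha_1(z;\theta,\omega)\,\alpha_2^{(m)}(z;\theta,\omega)=\alpha_2(z;\theta,\omega)\,\alpha_1^{(m)}(z;\theta,\omega),\qquad m\ge2 .
\end{equation}
If one of the functions $\alpha_j(\cdot\,;\theta,\omega)$ vanishes identically, then so does the other by \eqref{eq:prod}, and \eqref{eq:cross} is trivial. Otherwise let $R=\alpha_2/\alpha_1$. By \eqref{eq:prod},
\[
R(z)R(z+i\pi)=1,\qquad\text{and therefore}\qquad R(z+2\pi i)=R(z).
\]
Theorem \ref{thm:ent}, applied to the relation $\alpha_2-R\alpha_1=0$, gives $\alpha_2^{(m)}=R\alpha_1^{(m)}$. This is \eqref{eq:cross}.

\smallskip
\emph{Step 2: the forward direction.} By \eqref{eq:prod}, the right-hand side of \eqref{eq:opt} is the same for both scatterers. Hence $b_0(z):=\alpha_1(z;\omega,\omega)-\alpha_2(z;\omega,\omega)$ has period $i\pi$. Theorem \ref{thm:ent} gives
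\begin{equation}\label{eq:diag}
\alpha_1^{(m)}(z;\omega,\omega)=\alpha_2^{(m)}(z;\omega,\omega),\qquad m\ge2 .
\end{equation}

\smallskip
\emph{Step 3: the projections.} All terms of \eqref{eq:cross} and \eqref{eq:diag} are holomorphic off $\Po$, so these identities hold at the given point $z$. Let $\Pi_j=\Pi_\kappa(\A_j(z))$. By Lemma \ref{lem:proj},
\begin{equation}\label{eq:PiPi}
\alpha_1(z;\theta,\omega)\,\Pi_2(\theta,\omega)=\alpha_2(z;\theta,\omega)\,\Pi_1(\theta,\omega),
\qquad\Pi_1(\omega,\omega)=\Pi_2(\omega,\omega).
\end{equation}
Integrating the second identity shows that $\Pi_2$ has rank one, like $\Pi_1$. Thus $\Pi_j(\theta,\omega)=e_j(\theta)f_j(\omega)$, where $e_j$ and $f_j$ are eigenfunctions of $\A_j(z)$ and of its transpose. They are real-analytic, and $e_1f_1=e_2f_2\not\equiv0$.

Multiply the first identity in \eqref{eq:PiPi} by $e_1(\omega)e_2(\omega)$. The factor $e_1f_1=e_2f_2$ is nonzero on a dense set, and cancelling it gives \eqref{eq:gauge}.
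\end{proof}

\subsection{Existence of a simple eigenvalue}

\begin{proposition}\label{prop:simple}
Every potential $q\not\equiv0$ which is not exceptional satisfies Assumption \ref{ass}.
\end{proposition}

\begin{proof}
Let $H=-\Delta+q$.

\smallskip
\emph{Case 1: $H$ has negative spectrum.} The bottom $-p_0^2$ of the spectrum is then an isolated simple eigenvalue, with a normalized eigenfunction $\psi>0$ \cite[Section XIII.12]{RS78}. For real $p\ne p_0$ near $p_0$ we have
\[
W(-p^2,\log p)=q-q(H+p^2)^{-1}q .
\]
Hence, uniformly on $\Sp\times\Sp$,
\begin{equation}\label{eq:residue}
\lim_{p\to p_0}(p^2-p_0^2)\,\alpha\big(\log p+\tfrac{i\pi}2;\theta,\omega\big)=-g(\theta)g(-\omega),
\end{equation}
where $g(\theta):=\int e^{p_0\theta\cdot x}q\psi\,dx$.

We have $\psi=-\Phi_{-p_0^2,\log p_0}(q\psi)$. By the maximum principle, $\psi$ is bounded below outside $\Omega$ by a positive multiple of the function $\Phi_{-p_0^2,\log p_0}$. Comparing these two facts with \eqref{eq:yukawa} gives $g<0$ on $\Sp$. The limit in \eqref{eq:residue} therefore has rank one and nonzero trace, so it has a simple nonzero eigenvalue. The same is then true of $\A(\log p+i\pi/2)$ for $p\neq p_0$ close to $p_0$.

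\smallskip
\emph{Case 2: $H\ge0$.} The pair $(\lambda,L)=(-1,0)$ is regular, so $\lambda\mapsto(1+\Phi_{\lambda,0}q)^{-1}$ is meromorphic on $\C$. It is enough to find an integer $\sigma$ such that
\begin{equation}\label{eq:limit}
k^\sigma F(k,0)\ \text{ tends, as $k\to0$, to an operator with a simple nonzero eigenvalue.}
\end{equation}
Indeed, $F(k,0)$ then has such an eigenvalue for small $k>0$, and so does $\A(\log k)$ by Lemma \ref{lem:mob}, provided that $\log k\notin\Po$.

We first record a consequence of $H\ge0$. Let $v\in H^1_{\rm loc}$ be real, with $\nabla v\in L^2$ and $v=O(|x|^{1-n})$. A cutoff argument shows that
\[
\mathcal Q(v):=\int(|\nabla v|^2+qv^2)\,dx\ge0 .
\]
If $v\ge0$ and $\mathcal Q(v)=0$, then $v$ minimizes $\mathcal Q$, so $\Delta v=qv$. Outside $\Omega$ the function $v$ is harmonic. Its spherical means are therefore combinations of $1$ and $r^{2-n}$, or of $1$ and $\log r$ if $n=2$. They are $O(r^{1-n})$, so they vanish, and $v=0$ outside $\Omega$. By Harnack's inequality, $v\equiv0$. Thus
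\begin{equation}\label{eq:Q}
v\ge0\ \text{ and }\ \mathcal Q(v)=0\quad\Longrightarrow\quad v\equiv0 .
\end{equation}

Let $\mathcal N=\ker(1+\Phi_{0,0}q)$, which is spanned by real functions. Extend a real $\psi\in\mathcal N$ to $\R^n$ by $\psi=-\Phi_{0,0}(q\psi)$. If $\int q\psi\,dx=0$, then $\psi=O(|x|^{1-n})$ and $\nabla\psi=O(|x|^{-n})$. Green's formula gives $\mathcal Q(|\psi|)=\mathcal Q(\psi)=0$, and so $\psi=0$ by \eqref{eq:Q}. Hence $\psi\mapsto\int q\psi\,dx$ is injective on $\mathcal N$, and $\dim\mathcal N\le1$.

Suppose that $\mathcal N=\C\psi$ with $\psi\ne0$. Then
\[
(1+\Phi_{\lambda,0}q)^{-1}=\lambda^{-r}\big(C+O(\lambda)\big),
\]
where $r\ge1$ and the range of $C$ is $\mathcal N$. The operator $qC$ is symmetric, with range $\C q\psi$. Hence $qC=c\,\langle q\psi,\cdot\rangle\,q\psi$ with $c\ne0$. It follows that $k^{2r}F(k,0)$ tends to the nonzero constant kernel $c\,(\int q\psi\,dx)^2$, and \eqref{eq:limit} holds.

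Suppose now that $\mathcal N=\{0\}$. Let $\phi$ be the real solution of $\phi=1-\Phi_{0,0}(q\phi)$, and put
\[
s=\int q\phi\,dx,\qquad d=\int x\,q\phi\,dx\in\R^n .
\]
Since $W(\lambda,0)$ is symmetric and holomorphic at $\lambda=0$, and $W(0,0)1=q\phi$, we have
\[
F(k,0;\theta,\omega)=s-ik\,d\cdot(\theta-\omega)+O(k^2).
\]
If $s\ne0$, then \eqref{eq:limit} holds with $\sigma=0$. If $s=0$ and $d\ne0$, it holds with $\sigma=-1$. Indeed, the kernel $-i\,d\cdot(\theta-\omega)$ has rank two, and its nonzero eigenvalues are $\pm|\Sp||d|/\sqrt n$.

Finally, if $s=0$ and $d=0$, the multipole expansion gives $\phi=1+O(|x|^{-n})$. The negative part $\phi_-$ then has compact support, and testing $\Delta\phi=q\phi$ with it gives $\mathcal Q(\phi_-)=0$. By \eqref{eq:Q} and Harnack's inequality, $\phi>0$. So $q$ is exceptional, contrary to the hypothesis.
\end{proof}

\begin{remark}\label{rem:exc}
Let $q$ be exceptional, with $\phi$ as in Definition \ref{def:exc}. The existence of a positive solution implies $H\ge0$. Also $\int q\phi\,dx=\int\Delta\phi\,dx=0$, so $q$ changes sign.

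Suppose that $tq$ is exceptional as well for some $t>1$, with solution $\phi_t$. Then $v=\phi_t^{1/t}$ satisfies $\Delta v=qv-(t-1)|\nabla v|^2/v$. Green's formula gives
\[
0=\int(v\Delta\phi-\phi\Delta v)\,dx=(t-1)\int\frac{\phi}{v}|\nabla v|^2\,dx .
\]
Hence $v$ is constant and $q\equiv0$, a contradiction. So each ray contains at most one exceptional potential.
\end{remark}

\subsection{Global uniqueness for potentials}
We use the estimate $\|\Phi_{k^2,\log k-i\pi/2}\|_{L^2(\Omega)\to L^2(\Omega)}\le C/k$ for $k\ge1$; see \cite{Agm75}. It yields the Born formula
\begin{equation}\label{eq:born}
a(k,\theta,\omega)=\widehat q\big(k(\theta-\omega)\big)+O(1/k),\qquad k\to\infty,
\end{equation}
uniformly in $\theta,\omega$. We remove the gauge in \eqref{eq:gauge} by forming triple products, a device known from the bispectrum in signal processing \cite{YI92}.

\begin{proof}[Proof of Theorem \ref{thm:pot}]
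Proposition \ref{prop:gauge} and \eqref{eq:born} give $|\widehat q_1|=|\widehat q_2|$. This settles the case $q_1\equiv0$. By Proposition \ref{prop:simple}, we may now suppose that $q_1$ satisfies Assumption \ref{ass}.

Then $\A_1(z)$ has a simple nonzero eigenvalue for all $z$ in a nonempty open set $U\subset\C\setminus\Po$. Let $z\in U$ and $\theta_1,\theta_2,\theta_3\in\Sp$, and put
\[
B_j:=\alpha_j(z;\theta_1,\theta_2)\,\alpha_j(z;\theta_2,\theta_3)\,\alpha_j(z;\theta_3,\theta_1).
\]
Multiply the three corresponding instances of \eqref{eq:gauge}. Both sides contain the factor $\prod_{\ell=1}^3e_1(\theta_\ell)e_2(\theta_\ell)$, which is nonzero on a dense subset of $\Sp^3$. Hence $B_1=B_2$ for $z\in U$. By analytic continuation, $B_1=B_2$ for all $z$.

Fix $e\in\Sp$ and a unit vector $\omega\perp e$. Put
\[
g_j(t)=\widehat q_j(te),\qquad \theta(t)=\omega\cos(t/k)+e\sin(t/k),
\]
so that $k(\theta(t)-\theta(t'))\to(t-t')e$ as $k\to\infty$. Apply $B_1=B_2$ to the directions $\theta(s+t),\theta(t),\theta(0)$, and let $k\to\infty$. By \eqref{eq:born},
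\[
g_1(s)g_1(t)g_1(-s-t)=g_2(s)g_2(t)g_2(-s-t),\qquad s,t\in\R .
\]

Suppose that $g_1\not\equiv0$. The meromorphic function $\rho=g_2/g_1$ has modulus one on $\R$, so it has no real poles. Since the potentials are real, $\rho(-t)=\overline{\rho(t)}=1/\rho(t)$. The last display now says that $\rho(s+t)=\rho(s)\rho(t)$. Therefore
\begin{equation}\label{eq:lines}
\widehat q_2(te)=e^{-it\,x(e)}\,\widehat q_1(te),\qquad t\in\R,
\end{equation}
for some real number $x(e)$.

It remains to show that $x(e)$ is linear in $e$. Let $Q$ be the first nonzero homogeneous term in the Taylor series of $\widehat q_1$ at the origin, and let $N$ be its degree. Let $P$ be the term of degree $N+1$ in the series of $i(\widehat q_2-\widehat q_1)$. If $Q(e)\ne0$, then comparing the coefficients of $t^{N+1}$ in \eqref{eq:lines} gives $x(e)=P(e)/Q(e)$. Thus
\[
\widehat q_2=e^{-iP/Q}\,\widehat q_1
\]
on $\R^n\setminus\{Q=0\}$, and hence on the connected set $\C^n\setminus\{Q=0\}$.

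If $Q$ did not divide $P$, there would be a complex line on which $P/Q$ has a pole and $\widehat q_1\not\equiv0$. On this line the meromorphic function $\widehat q_2/\widehat q_1$ would have an essential singularity, which is impossible. So $P/Q$ is a linear form $x_0\cdot\xi$, and $x_0$ is real because $x(e)$ is. We conclude that $q_2=q_1(\cdot-x_0)$.
\end{proof}

\subsection{Global uniqueness for obstacles}
There is no Born formula for obstacles, so we identify the gauge at one fixed energy. We use Schiffer's theorem: two obstacles whose amplitudes agree on $\Sp\times\Sp$ for one $k>0$ coincide \cite[Theorem 5.1]{CK19}. It is stated there for $n=3$. Its proof uses Rellich's lemma and the finite multiplicity of Dirichlet eigenvalues, and it applies in every dimension.

\begin{proof}[Proof of Theorem \ref{thm:obs}]
\emph{Step 1: a simple eigenvalue.} Choose $L_0\in\R$ such that the operators $S_{0,L_0}$ of both obstacles are positive definite. Any $L_0$ will do if $n\ge4$, and any sufficiently negative one if $n=2$; see \cite[Chapter 8]{McL00}. As $k\to0$, the kernel $F_j(k,L_0)$ tends uniformly to the constant
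\[
\gamma_j=\langle1,W_j(0,L_0)1\rangle>0 .
\]
So, for small $k>0$, the operator $F_j(k,L_0)$ has a simple eigenvalue $\mu_j$ close to $\gamma_j|\Sp|$, with an eigenfunction $e_j$ satisfying $|e_j-1|<\frac12$ on $\Sp$. Its other eigenvalues are smaller in modulus than both $|\mu_1|$ and $|\mu_2|$.

Fix such a $k$ with $z=\log k\notin\Po$, and drop it from the notation. By Lemma \ref{lem:mob}, the nonzero spectra of $F_j(k,L_0)$ and $\A_j(z)$ are related by a M\"obius map which does not depend on $j$. Proposition \ref{prop:gauge} then shows that $\mu_1$ is an eigenvalue of $F_2(k,L_0)$, so that $\mu_1=\mu_2$. It also gives, with $\chi=e_2/e_1$,
\begin{equation}\label{eq:chi}
\chi(\omega)\,a_2(\theta,\omega)=\chi(\theta)\,a_1(\theta,\omega),\qquad\theta,\omega\in\Sp .
\end{equation}

\smallskip
\emph{Step 2: the gauge has no complex zeros or poles.} Let $u,v\in\Sp$ be orthogonal, and complexify the great circle through them by
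\[
\theta(s)=\frac{s+s^{-1}}2\,u+\frac{s-s^{-1}}{2i}\,v,\qquad s\in\C\setminus\{0\}.
\]
By the definition of $F$, the function $a_j(\theta(s),\omega)$ extends holomorphically from $|s|=1$ to $\C\setminus\{0\}$. It is bounded there by $Ce^{C(|s|+1/|s|)}$. The same holds for $e_j(\theta(s))$, since $e_j$ lies in the range of $\A_j(z)$. Identity \eqref{eq:chi} persists for $\theta=\theta(s)$ and real $\omega$.

Suppose that $\chi(\theta(s))$ has a pole at $s_0$, and let $\zeta=-ik\theta(s_0)$. Then \eqref{eq:chi} gives $a_1(\theta(s_0),\omega)=0$ for all $\omega\in\Sp$. By the symmetry of $W_1=W_1(k^2,z-i\pi/2)$, the density $\varphi=W_1e^{\zeta\cdot x}$ satisfies
\[
\langle\varphi,e^{ik\omega\cdot x}\rangle=0\qquad\text{for all }\omega\in\Sp .
\]
The outgoing single layer potential of $\varphi$ thus has zero far field. By Rellich's lemma it vanishes on the connected set $\R^n\setminus\overline{D_1}$. But its trace on $\partial D_1$ is $e^{\zeta\cdot x}$, which vanishes nowhere. So $\chi(\theta(s))$ has no poles. Exchanging the two obstacles shows that it has no zeros either.

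\smallskip
\emph{Step 3: the gauge is a translation.} The function $\log e_j(\theta(s))$ is holomorphic near $|s|=1$. Splitting its Laurent series, we write
\[
e_j(\theta(s))=g_j(s)\,h_j(1/s),
\]
where $g_j$ and $h_j$ are holomorphic and zero-free near the closed unit disc. The formula $g_j(s)=e_j(\theta(s))/h_j(1/s)$, for $|s|\ge1$, extends $g_j$ to an entire function of exponential type. By Step 2, $g_1$ and $g_2$ have the same zeros, with multiplicities. Hadamard's factorization theorem gives $g_2/g_1=e^{c+c's}$. The same argument applies to $h_1$ and $h_2$.

Hence, on every great circle, $\log\chi$ is the restriction of an affine function. Its even part is constant on every great circle, and so on $\Sp$. Its odd part, extended homogeneously of degree one, is linear on every two-dimensional subspace, and so on $\R^n$. Therefore $\chi(\theta)=Ce^{\xi\cdot\theta}$ with $\xi\in\C^n$.

The real-analytic kernel $a_1$ is not identically zero, and $|a_1|=|a_2|$. So \eqref{eq:chi} forces $|\chi|$ to be constant, which means that $\xi=-ikx_0$ with $x_0\in\R^n$. Now \eqref{eq:chi} reads
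\[
a_2(\theta,\omega)=e^{-ik(\theta-\omega)\cdot x_0}\,a_1(\theta,\omega).
\]
The right-hand side is the amplitude of $D_1+x_0$, and Schiffer's theorem gives $D_2=D_1+x_0$.
\end{proof}

\section*{Statements and Declarations}

\noindent\textbf{Data availability statement.} This work is theoretical and involves no data.

\end{document}
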